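\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\te}{{\theta}}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\del}{{\delta}}
\newcommand{\Del}{{\Delta}}
\newcommand{\gam}{{\gamma}}
\newcommand{\Gam}{{\Gamma}}
\newcommand{\up}{{\upsilon}}
\newcommand{\sig}{{\sigma}}
\newcommand{\al}{{\alpha}}
\newcommand{\be}{{\beta}}
\newcommand{\ka}{{\kappa}}
\newcommand{\la}{{\lambda}}
\newcommand{\bbI}{{\mathbb I}}
\newcommand{\bbN}{{\mathbb N}}
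\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\bbZ}{{\mathbb Z}}
\begin{document}
\title[Strong approximations on Cantor sets]{Strong approximations for
nonconventional sums\\ on Cantor sets with applications\\ to discrepancy and
dyadic approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}\noindent
Let $p$ and $q$ be multiplicatively independent integers and let the base $p$
digits of $x$ follow a Gibbs measure. For instance, $x$ may be a random point
of the middle third Cantor set and $q=2$. We prove that the sums
$\sum_{n\leq t}F(q^nx,q^{2n}x,...,q^{\ell n}x)$, once centered, are almost
surely within $O(t^{\frac 12-\gam})$ of the same Gaussian process that arises
for a uniformly distributed $x$. The central limit theorem, the law of
iterated logarithm and the almost sure central limit theorem follow. We also
find the exact law of iterated logarithm for the discrepancy of $(q^nx)$ and
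prove Velani's conjecture on dyadic approximation in the Cantor set. The main
tool, derived from the subspace theorem, shows that only $N^{o(1)}$ of the
powers $q^n$, $n\leq N$, have $O(\ln N)$ nonzero digits in base $p$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec1}

The subject of this paper is the nonconventional sums
\begin{equation}\label{1.1}
\Xi(t)=\sum_{1\leq n\leq t}\big(F(X(n),X(2n),...,X(\ell n))-\bar F\big),
\qquad X(n)=q^nx\ \ \mathrm{mod}\ 1,
\end{equation}
where $q\geq 2$ is an integer, $F$ is a piecewise H\"older function with
Lebesgue integral $\bar F$, and $x$ is drawn from a fractal measure built in
another base $p$. The basic example is $q=2$ with $x$ a random point of the
middle third Cantor set. If $F$ is a product of indicators, then $\Xi$ measures
fluctuations in the number of multiple returns to a set, the quantity whose
averages were studied by Furstenberg \cite{Fu2}. For $\ell=1$ the sums
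(\ref{1.1}) include the centered sum of the first binary digits of $x$.

When $X(n)$ is a fast mixing process with suitable stationarity properties,
Kifer and Varadhan \cite{KV} proved a functional central limit theorem for
$\Xi$. Kifer \cite{Ki} then obtained an almost sure Gaussian approximation,
and from it a law of iterated logarithm and an almost sure central limit
theorem. This theory covers (\ref{1.1}) for a uniformly distributed $x$, where
the case $\ell=1$ goes back to Kac \cite{Kac}. It requires the law of $x$ to be
adapted to the map which is being iterated.

A principle originating in Furstenberg's work \cite{Fu1} says that expansions
in multiplicatively independent bases have no structure in common. It suggests
that a measure built in base $p$ should produce the same base $q$ statistics
as the Lebesgue measure. For the law of large numbers with $\ell=1$ this is
well understood. Cassels \cite{Ca} and Schmidt \cite{Sc} showed that almost
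every point of the Cantor set is normal in base 2. Host \cite{Ho} and Hochman
and Shmerkin \cite{HS} extended this to ergodic invariant measures of positive
entropy. Fluctuations are harder. The process $X(n)$ is not stationary and
the Fourier transform of the law of $x$ does not tend to zero. The method of
Cassels and Schmidt bounds $\sum_{n\leq N}|Ee^{2\pi iq^nx}|$ by $N^{1-\del}$
with a small $\del>0$, which does not even locate the mean of $\Xi(N)$ within
$\sqrt N$. To the best of our knowledge, the central limit theorem for the
binary digits of a point of the Cantor set has not been proved before.

We show that the conclusions of \cite{Ki} hold for all Gibbs measures in base
$p$, with exactly the Gaussian process of the Lebesgue case. We also extend to
these measures the law of iterated logarithm for the discrepancy, due to
Philipp \cite{Ph} and, with the exact constant, to Fukuyama \cite{Fk}.

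The same estimate settles a recurrence problem. Velani conjectured (see
\cite{ACY}) that for a monotone $\psi$ the set of $x$ such that $2^nx$ is within
$\psi(n)$ of an integer infinitely often has Cantor measure 0 or 1 according as
$\sum\psi(n)$ converges or diverges. For $\psi(n)=n^{-\tau}$ the predicted
threshold is $\tau=1$. After the first results in \cite{ACY}, full measure was
obtained in \cite{Ba} for $\tau\leq 0.01$, and measure zero in \cite{ABCY} for
$\tau$ above a bound slightly smaller than $\ln 3/\ln 2$. We prove the
conjecture, allowing arbitrary moving centers.

All these results come from Proposition \ref{prop3.3}, which in particular
replaces $N^{1-\del}$ above by $N^\ve$. It concerns the number of digits of
$q^n$ in base $p$. Senge and Straus \cite{SS} showed that this number tends to
infinity, and Stewart \cite{St} gave a lower bound of order $\ln n/\ln\ln n$.
We need an arbitrarily large multiple of $\ln n$, but we can afford exceptions,
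and so we compare two exponents $n$ and $n'$. By the subspace theorem, $q^n$ and
$q^{n'}$ cannot both have few digits at depth comparable to $|n-n'|$ below the
leading one. A number with $O(\ln N)$ digits has few digits at most dyadic
depths. Hence the set of bad exponents can branch only at a small proportion
of scales, and so it is very small.

The use of the subspace theorem for numbers with few digits is familiar (see,
for instance, \cite{CZ}), and our signed digits are those of the
Erd\H os--Kahane argument (see \cite{PSS}). The comparison of two exponents
with the count over scales seems to be new. The probabilistic part combines
Gordin's martingale approximation \cite{Go} with the decomposition of $F$ from
\cite{KV} and \cite{Ki}.

\section{Preliminaries and main results}\label{sec2}

Fix integers $p,q\geq 2$ such that $\la=\ln q/\ln p$ is irrational. Let
$d_1,d_2,...$ be random digits with values in $\{0,...,p-1\}$ on a probability
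space $(\Omega,\cF,P)$, and let $\cF_k$ be generated by $d_1,...,d_k$. Set
\[
x=\sum_{k\geq 1}d_kp^{-k},\qquad X(n)=q^nx\in\bbT=\bbR/\bbZ,\qquad
\cG_t=\cF_{[\la t]}\quad(t\geq 0).
\]
On an atom of $\cG_t$ the point $x$ varies by at most $pq^{-t}$. We write
$e(y)=e^{2\pi iy}$ and denote by $\|y\|$ the distance from $y$ to $\bbZ$. For
a real $\xi$ put
\begin{equation}\label{2.1}
w(\xi,k)=\#\big\{i>k:\ \|\xi p^{-i}\|\geq 1/(p+1)\big\}.
\end{equation}

\begin{assumption}\label{ass2.1}
There exist $C,c>0$ and an integer $g\geq 1$ such that for all $k,j\geq 0$,
all real $\xi$ and all words $\omega$ of length $j$, almost surely,
\begin{equation}\label{2.2}
|E(e(\xi x)|\cF_k)|\leq Ce^{-cw(g\xi,k)},
\end{equation}
\begin{equation}\label{2.3}
P\{d_{k+1}\cdots d_{k+j}=\omega\,|\,\cF_k\}\leq Ce^{-cj}.
\end{equation}
\end{assumption}

For the Cantor measure $p=3$ and the digits are independent and equal to 0 or
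2 with probability $\frac 12$. The left hand side of (\ref{2.2}) is then
$\prod_{i>k}|\cos(2\pi\xi3^{-i})|$, and so the assumption holds with $g=2$.
More generally, it holds for the Gibbs measure of any H\"older potential on a
topologically mixing subshift of finite type with at least two symbols (Lemma
\ref{lem3.6}). This includes all nonatomic Bernoulli measures, and among them
the Lebesgue measure.

Next, let $Z\subset[0,1)$ be a finite set containing 0. Its complement is a
union of open intervals, and we call a product of $\ell$ such intervals a box.
We assume that $F:\bbT^\ell\to\bbR$ is a Borel function such that for some $K$
and $\ka\in(0,1]$,
\begin{equation}\label{2.4}
|F|\leq K\quad\mbox{and}\quad|F(y)-F(y')|\leq K\max_i|y_i-y_i'|^\ka\quad
\mbox{if $y,y'$ lie in one box.}
\end{equation}
Following \cite{KV}, write $F-\bar F=F_1+\cdots+F_\ell$, where
\begin{equation}\label{2.5}
F_i(y_1,...,y_i)=\int F\,dy_{i+1}\cdots dy_\ell-\int F\,dy_i\cdots dy_\ell .
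\end{equation}
These functions satisfy (\ref{2.4}) with $2K$ in place of $K$, and
$\int F_i\,dy_i=0$. Moreover,
\begin{equation}\label{2.6}
\Xi(t)=\sum_{i=1}^\ell\Psi_i(it),\qquad
\Psi_i(t)=\sum_{1\leq n\leq t/i}F_i(X(n),...,X(in)).
\end{equation}

The limiting covariances are those of \cite{KV} for the Lebesgue measure.
Given $i,j\leq\ell$, let $\up$ be their greatest common divisor, $i=\up i'$ and
$j=\up j'$. For $u\in\bbZ$ set
\[
a_{ij}(u)=EF_i(y_1,...,y_i)F_j(z_1,...,z_j).
\]
Here all variables are uniform on $\bbT$ and independent, except that for
$\eta=1,...,\up$ we put $y_{\eta i'}=q^{\eta u}z_{\eta j'}$ if $u\geq 0$, and
$z_{\eta j'}=q^{\eta|u|}y_{\eta i'}$ if $u<0$. Then
\begin{equation}\label{2.7}
|a_{ij}(u)|\leq Cq^{-\ka|u|}.
\end{equation}
Indeed, let $u>0$ and integrate first in $z_j$. The function
$F_i(...,q^{\up u}z_j)$ has zero mean on each of the $q^{\up u}$ equal
subintervals of $[0,1)$, while $F_j$ oscillates by $O(q^{-\ka u})$ on all but
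boundedly many of them. The case $u<0$ is symmetric. Define
\begin{equation}\label{2.8}
D_{ij}=\frac{\up}{ij}\sum_{u\in\bbZ}a_{ij}(u),\qquad
R(s,t)=\sum_{1\leq i,j\leq\ell}D_{ij}\min(is,jt).
\end{equation}
These quantities do not depend on $p$ or $P$. The notation $Y(t)\ll a(t)$ a.s.
will mean that $\limsup_{t\to\infty}|Y(t)|/a(t)<\infty$ almost surely.

\begin{theorem}\label{thm2.2}
Let Assumption \ref{ass2.1} and (\ref{2.4}) hold. Then the matrix $D=(D_{ij})$
is nonnegative definite, and on an extension of the probability space there
is a Brownian motion $G=(G_1,...,G_\ell)$ with covariance matrix $D$ such that
for some $\gam>0$,
\begin{equation}\label{2.9}
\Xi(t)-Q(t)\ll t^{\frac 12-\gam}\quad\mbox{a.s.},\qquad\mbox{where}\quad
Q(t)=\sum_{j=1}^\ell G_j(jt).
\end{equation}
\end{theorem}

The process $Q$ is Gaussian with covariance function $R$. Let $\eta_Q$ be its
law on $C[0,1]$. Denote by $Q_n\in C[0,1]$ the piecewise linear function with
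values $n^{-1/2}\Xi(k)$ at the points $k/n$.

\begin{corollary}\label{cor2.3}
Under the same conditions:

(i) The law of $Q_n$ converges weakly to $\eta_Q$.

(ii) Almost surely the sequence $(2\ln\ln n)^{-1/2}Q_n$ is relatively compact,
and its set of limit points is the unit ball of the Hilbert space with
reproducing kernel $R$. In particular,
$\limsup\Xi(n)/\sqrt{2n\ln\ln n}=\sqrt{R(1,1)}$ a.s.

(iii) Almost surely $(\ln n)^{-1}\sum_{k\leq n}k^{-1}\del_{Q_k}$ converges
weakly to $\eta_Q$.
\end{corollary}

For example, let $s_N$ be the number of ones among the first $N$ binary digits
of a random point of the Cantor set. Then $(2s_N-N)/\sqrt N$ is asymptotically
standard normal, and $\limsup(2s_N-N)/\sqrt{2N\ln\ln N}=1$ a.s.

For an interval $I=[a,b)\subset[0,1)$ let $\sig^2(I)$ be the value of $D_{11}$
for $\ell=1$ and $F=\bbI_I$. Set $\Sigma_q=\sup_I\sig(I)$, and consider the
discrepancy
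\[
\cD_N=\sup_I\Big|\frac 1N\#\{1\leq n\leq N:\ X(n)\in I\}-|I|\Big|.
\]

\begin{theorem}\label{thm2.4}
Under Assumption \ref{ass2.1},
\[
\limsup_{N\to\infty}\frac{N\cD_N}{\sqrt{2N\ln\ln N}}=\Sigma_q\quad\mbox{a.s.}
\]
\end{theorem}

The constants $\Sigma_q$ were computed in \cite{Fk}; for instance,
$\Sigma_2=\sqrt{42}/9$. Thus Theorem \ref{thm2.4} gives the exact rate in the
theorem of Cassels and Schmidt.

\begin{theorem}\label{thm2.5}
Let Assumption \ref{ass2.1} hold, let $\psi:\bbN\to[0,\infty)$ be
nonincreasing and let $z_n\in\bbT$ be arbitrary. Then
\[
P\{\|X(n)-z_n\|<\psi(n)\ \mbox{for infinitely many}\ n\}=
\begin{cases}0&\mbox{if }\sum\psi(n)<\infty,\\
1&\mbox{if }\sum\psi(n)=\infty.\end{cases}
\]
\end{theorem}

Velani's conjecture is the case of the Cantor measure with $q=2$ and $z_n=0$.

\begin{remark}\label{rem2.6}
There is no uniform mixing rate here. For the Cantor measure,
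$|E(e(2^nx)|\cF_k)|=|\phi(2^n3^{-k})|$, where $\phi(\xi)=Ee(\xi x)$, and
$|\phi(3^j)|=|\phi(1)|>0$ for all $j\geq 0$. Since the ratio of a power of 2 to
a power of 3 can be arbitrarily close to 1, the quantity
$\sup_{n\geq L}|E(e(2^nx)|\cG_{n-L})|$ does not tend to zero as $L\to\infty$.
Corollary \ref{cor3.4} replaces such a rate by a bound on the number of times
$n$ at which mixing fails.
\end{remark}

\begin{remark}\label{rem2.7}
The constants in Section \ref{sec3} are ineffective, because they come from
the subspace theorem. We have not tried to optimize $\gam$ in (\ref{2.9}), and
our results do not cover arbitrary invariant measures of positive entropy.
\end{remark}

\section{Digits of powers}\label{sec3}

We use the following consequence of the $p$-adic subspace theorem. It is
Theorem 2 of \cite{Ev} for the rational field, with the sum measured at the
infinite place. For an integer $y\ne 0$ let $\langle y\rangle$ be the largest
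positive divisor of $y$ coprime to $pq$.

\begin{theorem}\label{thm3.1}
For any $m\geq 1$ and $\ve>0$ there is $c>0$ such that
\[
|y_1+\cdots+y_m|\prod_{i=1}^m\langle y_i\rangle\geq c\max_i|y_i|^{1-\ve}
\]
for all integers $y_1,...,y_m$ having no vanishing nonempty subsum.
\end{theorem}

For $\xi>0$ let $\te=\xi p^{-[\log_p\xi]}\in[1,p)$. Let $\nu_k$, $k\geq 0$, be
the integer nearest to $\te p^k$, with ties rounded up, and set
$\be_k=\nu_k-p\nu_{k-1}$. Then $|\be_k|\leq p$ and
\begin{equation}\label{3.1}
\nu_v=\nu_up^{v-u}+\sum_{u<k\leq v}\be_kp^{v-k}\quad\mbox{for}\quad u<v.
\end{equation}
Since $|\be_k|\leq\|\te p^k\|+p\|\te p^{k-1}\|$, we also have
\begin{equation}\label{3.2}
\be_k=0\quad\mbox{if}\quad\max(\|\te p^k\|,\|\te p^{k-1}\|)<1/(p+1).
\end{equation}
We say that a level $i\geq 2$ is \emph{$s$-sparse} for $\xi$ if at most $s$ of
the numbers $\be_k$ with $2^{i-2}<k\leq 2^i$ are nonzero.

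\begin{lemma}\label{lem3.2}
There exist $\del\in(0,\frac 12\min(1,\la)]$ and, for every $s\in\bbN$, a constant
$C_s\geq 4/\del$ with the following property. Let $\Del\geq 1$, and let
$h,h',n,n'$ be integers with $1\leq h,h'\leq q^\Del$ and $j=n'-n\geq C_s\Del$.
Then the level $i=[\log_2(\del j)]$ is not $s$-sparse for both $hq^n$ and
$h'q^{n'}$.
\end{lemma}
\begin{proof}
The vectors of exponents in the prime factorizations of $p$ and $q$ are not
proportional. Hence there is $c_0>0$ such that, for all integers $j\geq 1$ and
$t$, the numerator or the denominator of the reduced fraction $q^jp^{-t}$ is at
least $e^{c_0j}$. Put $\del=\frac 12\min(1,\la,c_0/\ln p)$.

Suppose that the level $i$ is $s$-sparse for both numbers. Mark the quantities
related to $h'q^{n'}$ with a prime, and set $v=2^i$ and $u=v/4$. There is an
integer $t$ with $h'q^j\te=hp^t\te'$. Clearly $hp^t\leq ph'q^j$, and $t\geq 0$
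if $C_s$ is large. Multiplying by $p^v$ and rounding, we get
\begin{equation}\label{3.3}
|h'q^j\nu_v-hp^t\nu_v'|\leq ph'q^j.
\end{equation}
Expand $\nu_v$ and $\nu'_v$ by (\ref{3.1}) and omit the zero terms. This
represents $h'q^j\nu_v-hp^t\nu'_v$ as a sum of two groups of nonzero integers
$y$, with at most $s+1$ members in each. Since $\nu_u,\nu'_u\leq p^{u+1}$,
\begin{equation}\label{3.4}
\prod\langle y\rangle\leq q^{(2s+2)\Del}p^{2u+2s+2}.
\end{equation}

Any vanishing subsum has the form $h'q^jU-hp^tU'=0$, where $U$ and $U'$ are
subsums of the two expansions (\ref{3.1}). In particular,
$|U|,|U'|\leq 2p^{v+1}$. If $U\ne 0$, then $q^jp^{-t}=hU'/(h'U)$, and so
\[
e^{c_0j}\leq 2q^\Del p^{v+1}\leq 2pq^\Del e^{c_0j/2}.
\]
This is impossible for large $C_s$. Hence $U=U'=0$.

Now delete a maximal subfamily with zero sum. The remaining family has no
vanishing subsum and has the same total. By the previous paragraph, its
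members from the first group still add up to $h'q^j\nu_v\geq h'q^jp^v$. So one
of them is at least $h'q^jp^v/(s+1)$. Theorem \ref{thm3.1} together with
(\ref{3.3}) and (\ref{3.4}) yields
\[
ph'q^j\cdot q^{(2s+2)\Del}p^{2u+2s+2}\geq
c(s,\ve)\big(h'q^jp^v\big)^{1-\ve}.
\]
As $v-2u=v/2$, this gives
$p^{v/2}\leq C(s,\ve)q^{(2s+3)\Del}(q^jp^v)^\ve$. Recall that
$\del j/2<v\leq\del j$, and choose $\ve\in(0,1)$ so that
$(qp^\del)^\ve\leq p^{\del/8}$. Then
$p^{\del j/8}\leq C(s,\ve)q^{(2s+3)\Del}$, which is false when $C_s$ is large.
\end{proof}

\begin{proposition}\label{prop3.3}
For any $A,\ve>0$ there is $C$ such that the following holds for all $N\geq 2$,
$\Del\geq 1$ and all integers $1\leq L\leq N$. Any interval of length $L$
contains at most $C\Del N^\ve$ integers $n\geq L$ for which
\begin{equation}\label{3.5}
w(hq^n,[\la(n-L)])\leq A\ln N\quad\mbox{with some integer}\quad
1\leq h\leq q^\Del.
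\end{equation}
\end{proposition}
\begin{proof}
For each such $n$ fix one $h$ as in (\ref{3.5}), and consider the numbers
$\te,\be_k$ attached to $\xi=hq^n$. Let $B(n)$ be the set of levels $i$ with
$4\leq 2^i\leq\del L$ which are not $s$-sparse for $\xi$. The integer $s$ will
be chosen below.

We claim that $|B(n)|\leq 4A\ln N/s$. We may assume that $\del L\geq 4$, and then
$\del L\leq\la L-1$. For $0\leq k\leq\del L$ we have $\te p^k=\xi p^{-k'}$, where
\[
k'=[\log_p\xi]-k>\la n-1-k\geq\la(n-L).
\]
By (\ref{3.5}) and (\ref{3.2}), at most $2A\ln N$ of the numbers $\be_k$ with
$1\leq k\leq\del L$ are nonzero. Each $k$ belongs to at most two of the
intervals $(2^{i-2},2^i]$, and the claim follows.

For a set $B$ of levels let $E_B$ consist of those $n$ from our interval for
which $B(n)=B$. Suppose that a subset of $E_B$ has diameter $j\geq C_s\Del$.
By Lemma \ref{lem3.2}, applied to its extreme points,
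$[\log_2(\del j)]\in B$. Cut this subset at the midpoint. Both parts have
diameter at most $j/2$, and so correspond to smaller levels. Therefore, after
at most $|B|$ rounds of cutting, $E_B$ falls into pieces of diameter less than
$C_s\Del$. Hence $|E_B|\leq 2^{|B|}(C_s\Del+1)$.

There are at most $\log_2N$ levels. So for any $z\in(0,1)$,
\[
\sum_{|B|\leq 4A\ln N/s}2^{|B|}\leq(2/z)^{4A\ln N/s}\sum_Bz^{|B|}
\leq(2/z)^{4A\ln N/s}(1+z)^{\log_2N}.
\]
Choosing first $z$ small and then $s$ large, we make this at most $N^\ve$.
\end{proof}

Given $N$ and $A$, we call an integer $n\geq L$ \emph{$(L,\Del)$-exceptional} if
\[
\|E(e(hq^nx)|\cG_{n-L})\|_\infty>N^{-A}\quad\mbox{for some integer $h$ with}\quad
0<|h|\leq q^\Del.
\]

\begin{corollary}\label{cor3.4}
Let Assumption \ref{ass2.1} hold. For any $A,\ve>0$ there is $C$ such that, for
$N\geq 2$, $\Del\geq 1$ and $1\leq L\leq N$, any interval of length $L$ contains
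at most $C\Del N^\ve$ integers which are $(L,\Del)$-exceptional.
\end{corollary}
\begin{proof}
By (\ref{2.2}), an exceptional $n$ satisfies (\ref{3.5}) with $g|h|$ in place
of $h$, with $\Del+g$ in place of $\Del$, and with another constant $A$.
\end{proof}

Discontinuities of $F$ and exceptional times will be handled by the following
crude bound.

\begin{lemma}\label{lem3.5}
Under Assumption \ref{ass2.1} there exist $C,\al>0$ such that
$P\{\|X(n)-z\|\leq r\}\leq Cr^\al$ for all $n\geq 0$, $z\in\bbT$ and $r>0$.
\end{lemma}
\begin{proof}
We may assume that $r\leq\frac 12$. Put $k=[\la n]$ and $j=[\log_p(1/r)]$. Given
$\cF_k$, the event confines $x$ to at most $p+2$ intervals of length
$2rq^{-n}\leq 2p^{-k-j}$. Each of them is compatible with at most four words
$d_{k+1}\cdots d_{k+j}$. It remains to apply (\ref{2.3}).
\end{proof}

We conclude the section by checking the assumption for Gibbs measures. The
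cancellation between two preimages used below is an elementary form of the
argument in \cite{Do}.

\begin{lemma}\label{lem3.6}
Let $\Omega\subset\{0,...,p-1\}^{\bbN}$ be a topologically mixing subshift of
finite type, defined by a transition matrix on at least two symbols. Let $P$
be the Gibbs measure of a H\"older potential on $\Omega$. Then Assumption
\ref{ass2.1} holds.
\end{lemma}
\begin{proof}
The bound (\ref{2.3}) is a standard property of Gibbs measures (see
\cite{Bo}). Also by \cite{Bo}, there is a positive H\"older function $J$ such
that the operator $\cL v(y)=\sum_{d:\,dy\in\Omega}J(dy)v(dy)$ satisfies
$\cL1=1$ and preserves integrals with respect to $P$. Let $|v|_\vartheta$ be the
least constant such that $|v(y)-v(y')|\leq|v|_\vartheta\vartheta^n$ whenever
$y,y'$ share their first $n\geq 1$ digits. Here $\vartheta<1$ is chosen so that
$|J|_\vartheta<\infty$. Define
\[
\cL_iv(y)=\sum_{d:\,dy\in\Omega}J(dy)e(d\xi p^{-i})v(dy).
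\]
Then $\|\cL_iv\|_\infty\leq\|v\|_\infty$ and
$|\cL_iv|_\vartheta\leq C_0\|v\|_\infty+\vartheta|v|_\vartheta$, where $C_0>0$
does not depend on $\xi$ or $i$. Put $C_1=2C_0/(1-\vartheta)$ and
$\|v\|_*=\max(\|v\|_\infty,|v|_\vartheta/C_1)$. We obtain
\begin{equation}\label{3.6}
\|\cL_iv\|_*\leq\|v\|_*\quad\mbox{and}\quad
|\cL_iv|_\vartheta/C_1\leq\tfrac 12(1+\vartheta)\|v\|_*.
\end{equation}

Choose two distinct admissible words $\omega',\omega''$ of equal length $r_0$
with the same first digit and the same last digit. Let $g$ be the absolute
value of the difference of the integers which they represent in base $p$.
Choose $r_1$ so that any two symbols can be connected by a word of length
$r_1$, and choose $r_2\geq 1$ with
$C_1\vartheta^{r_2}<1-\cos\frac\pi{p+1}$.

Suppose that $\|g\xi p^{-i}\|\geq 1/(p+1)$, and consider
$\cL_{i+r_1}\cdots\cL_{i-r_0-r_2+1}v(y)$. This is an average over preimages of
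$y$, with weights bounded below. Among the preimages there are two of the form
$\zeta\omega'\zeta'y$ and $\zeta\omega''\zeta'y$, where $\zeta$ and $\zeta'$
have lengths $r_2$ and $r_1$. The values of $v$ at these points differ by at
most $C_1\vartheta^{r_2}\|v\|_*$, and their phases differ by the factor
$e(\pm g\xi p^{-i})$. So the two values, taken with their phases, have a sum
of modulus at most $(1+\cos\frac\pi{p+1})\|v\|_*$. Together with (\ref{3.6}),
this shows that the above product of operators contracts $\|\cdot\|_*$ by a
fixed factor less than 1.

The indices greater than $k$ contain at least $c\,w(g\xi,k)-C$ disjoint blocks
of this kind. For a cylinder $[\omega]$ of length $k$,
\[
\big|E\,\bbI_{[\omega]}e(\xi x)\big|=\lim_{n\to\infty}
\Big|\int\cL_{k+n}\cdots\cL_{k+1}\big(\cL^k\bbI_{[\omega]}\big)dP\Big|,
\]
and $\|\cL^k\bbI_{[\omega]}\|_*\leq CP[\omega]$ by bounded distortion. This
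proves (\ref{2.2}).
\end{proof}

\section{Strong approximations}\label{sec4}

Assumption \ref{ass2.1} is in force from now on. We rely on the following
theorem from \cite{Zh}, in the form given in Theorem 3.2 of \cite{Ki} and the
comments after it. The sign $*$ denotes transposition.

\begin{theorem}\label{thm4.1}
Let $(M(t),\cG_t)$, $t\in\bbN$, be square integrable martingale differences in
$\bbR^\ell$. Suppose that for a covariance matrix $D$ and some $\be\in(0,1)$,
\[
\sum_{t\leq T}E(M(t)M(t)^*|\cG_{t-1})-TD\ll T^{1-\be}\quad\mbox{a.s.}
\]
and $\sum_tt^{\be-1}E\big(|M(t)|^2\bbI_{|M(t)|^2\geq t^{1-\be}}\big)<\infty$.
Then on an extension of the probability space there is a Brownian motion $G$
with covariance matrix $D$ such that
$\sum_{t\leq T}M(t)-G(T)\ll T^{\frac 12-\gam}$ a.s. for some $\gam>0$.
\end{theorem}

Fix constants $K_0\geq 1$ and $B>0$. Let $N$ be large and $\Del\geq(\ln N)^2$. By
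a \emph{$\Del$-array} we mean a family of real trigonometric polynomials
$U_t=U_t(x)$, $1\leq t\leq K_0N$, with the following properties:
\begin{itemize}
\item $|U_t|\leq K_0$, and the moduli of the coefficients of $U_t$ add up to at
most $N^B$;
\item every frequency occurring in $U_t$ has the form $hq^t+\xi$, with integers
$h,\xi$ such that $0<|h|\leq q^\Del$ and $|\xi|\leq q^{t-N/K_0}$.
\end{itemize}
Some of the $U_t$ may be zero.

\begin{lemma}\label{lem4.2}
For any $\ve>0$ there is $C$, independent of $N$ and $\Del$, such that the sum
$S=\sum_tU_t$ of any $\Del$-array satisfies
\begin{equation}\label{4.1}
\Big|E(S|\cG_T)-\sum_{t\leq T}U_t\Big|\leq C\Del N^\ve\quad
\mbox{a.s. for all integers }T\geq 0,
\end{equation}
\begin{equation}\label{4.2}
P\{|S|>\Del N^{\frac 12+2\ve}\}\leq Ce^{-N^\ve}.
\end{equation}
\end{lemma}
\begin{proof}
The derivative of $U_t$ is $O(N^Bq^{t+\Del})$. Hence
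$|E(U_t|\cG_T)-U_t|\leq CN^Bq^{-\Del}$ for $t\leq T-2\Del$, and these terms
contribute $O(1)$ to (\ref{4.1}). The terms with $T-2\Del<t\leq T$ contribute
$O(\Del)$.

Divide the times $t>T$ into $O(\ln N)$ ranges $L\leq t-T<2L$, where
$L=1,2,4,...$ and $L\leq K_0N$. For one such range put
$L'=\min(L,[N/(2K_0)])$, and define exceptional times with $A=B+2$. If
$|\xi|\leq q^{t-N/K_0}$, then $e(\xi x)$ varies by $O(q^{-N/(2K_0)})$ on each atom
of $\cG_{t-L'}$. Therefore, if $t$ is not $(L',\Del)$-exceptional,
\[
|E(U_t|\cG_{t-L'})|\leq N^B\big(N^{-A}+Cq^{-N/(2K_0)}\big)\leq CN^{-2}.
\]
The same bound holds for $E(U_t|\cG_T)$, since $T\leq t-L'$. The ratio $L/L'$ is
bounded, so by Corollary \ref{cor3.4} the range contains $O(\Del N^{\ve/2})$
exceptional times. Each of them contributes at most $K_0$. Summing over the
ranges, we obtain (\ref{4.1}).

By (\ref{4.1}), the martingale $E(S|\cG_T)$, $0\leq T\leq[K_0N]$, has initial
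value and increments of size $O(\Del N^\ve)$, and its final value is within
$O(\Del N^\ve)$ of $S$. Now (\ref{4.2}) follows from the Azuma inequality.
\end{proof}

Set $\Psi=(\Psi_1,...,\Psi_\ell)$. The next proposition is the main step in the
proof of Theorem \ref{thm2.2}.

\begin{proposition}\label{prop4.3}
For every large integer $N$ there are martingale differences $(M(t),\cG_t)$,
$N<t\leq 2N$, with $|M(t)|\leq CN^{1/100}$, such that with probability at least
$1-CN^{-2}$, for all integers $T\in(N,2N]$,
\begin{equation}\label{4.3}
\Big|\Psi(T)-\Psi(N)-\sum_{N<t\leq T}M(t)\Big|\leq CN^{1/100},
\end{equation}
\begin{equation}\label{4.4}
\Big|\sum_{N<t\leq T}E(M(t)M(t)^*|\cG_{t-1})-(T-N)D\Big|\leq CN^{19/20}.
\end{equation}
The constant $C$ and the lower bound on $N$ depend on $F$ only through
$\ell,K,\ka$ and the cardinality of $Z$.
\end{proposition}
\begin{proof}
Put $\ve=1/100$. Let $\tilde F_i$ be the convolution of $F_i$ with the Fej\'er
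kernel of order $H=N^{B_0}$ in each variable. Then $|\tilde F_i|\leq 2K$ and
$\int\tilde F_i\,dy_i=0$. Moreover, $|F_i-\tilde F_i|\leq CH^{-\ka/2}$ at points
whose coordinates are all farther than $H^{-1/2}$ from $Z$. By Lemma
\ref{lem3.5} we can fix the integer $B_0$ so large that, outside an event of
probability $O(N^{-2})$, replacing each $F_i$ by $\tilde F_i$ changes the left
hand side of (\ref{4.3}) by $O(1)$. We can also ensure that the numbers
$\tilde a_{ij}(u)$, defined through $\tilde F_i$ and $\tilde F_j$, satisfy
\begin{equation}\label{4.5}
|\tilde a_{ij}(u)-a_{ij}(u)|\leq CN^{-2}.
\end{equation}

Set $Y_i(t)=\tilde F_i(X(n),...,X(in))$ if $t=in\in(N,2N]$, and $Y_i(t)=0$
otherwise. A frequency of $Y_i(t)$ has the form
$h_iq^t+\sum_{a<i}h_aq^{at/i}$, where $h_i\ne 0$ and all $|h_a|\leq H$. Thus $Y_i$
is a $(\ln N)^2$-array for suitable $K_0$ and $B$. Let $Y=(Y_1,...,Y_\ell)$,
$S=\sum_tY(t)$ and
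\[
M(t)=E(S|\cG_t)-E(S|\cG_{t-1}).
\]
By (\ref{4.1}), applied with $\ve/2$,
\begin{equation}\label{4.6}
\Big|\sum_{N<t\leq T}(M(t)-Y(t))\Big|\leq CN^\ve\quad\mbox{for all}\quad
T\in(N,2N].
\end{equation}
This gives the bound on $M(t)$ and (\ref{4.3}).

We turn to (\ref{4.4}). Call an event \emph{likely} if its complement has
probability $O(e^{-N^\ve})$. We will intersect only polynomially many likely
events. Put $m=[N^{1/5}]$ and $I_a=(N+(a-1)m,N+am]$ for $1\leq a\leq N/m$. An
incomplete block contributes $O(mN^{2\ve})$ to (\ref{4.4}), so it suffices to
treat $T=N+bm$ with an integer $b$. Set
\[
\Gam_a=\sum_{t\in I_a}M(t),\qquad S_a=\sum_{t\in I_a}Y(t),\qquad
V_a=\sum_{t\in I_a}E(M(t)M(t)^*|\cG_{t-1}).
\]
The matrices $\Gam_a\Gam_a^*-V_a$ are martingale differences with respect to
$\cG_{N+am}$, and they are $O(m^2N^{2\ve})$. By the Azuma inequality the events
\[
\Big|\sum_{a\leq b}(\Gam_a\Gam_a^*-V_a)\Big|\leq m^2N^{3\ve}(N/m)^{1/2}
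\quad\mbox{and}\quad|\Gam_a|\leq m^{1/2}N^{2\ve}
\]
are likely. Also $|\Gam_a-S_a|\leq CN^\ve$ by (\ref{4.6}). On the intersection
of these events,
\begin{equation}\label{4.7}
\Big|\sum_{a\leq b}(V_a-S_aS_a^*)\Big|\leq CN^{\frac 9{10}+3\ve}.
\end{equation}

Fix $i$ and $j$. Let $J(u)$ be the set of pairs $(n,n')$ such that
$in-jn'=\up u$ and the numbers $in$, $jn'$ lie in one block $I_a$ with $a\leq b$.
This set is empty unless $|\up u|<m$. The $(i,j)$ entry of
$\sum_{a\leq b}S_aS_a^*$ equals
\begin{equation}\label{4.8}
\sum_u\sum_{(n,n')\in J(u)}Y_i(in)Y_j(jn').
\end{equation}

Fix $u$ as well. The product in (\ref{4.8}) involves $X$ at the times $kn$,
$k\leq i$, and $k'n'$, $k'\leq j$. Group these times according to the ratio
$\rho=k/i$ or $\rho=k'/j$. A group consists either of a single time or of two
times $\eta i'n$ and $\eta j'n'$, whose difference is $\eta u$. Let $\tau_\rho$ be
the least time in the group. Along $J(u)$ it is a strictly increasing function
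of $n$, and $\tau_\rho=\rho\,in+O(m)$. Distinct ratios differ by at least
$\ell^{-2}$. Hence the times $\tau_\rho$ are separated by at least
$N/\ell^2-O(m)$.

Expressing the later member of each pair through the earlier one, we obtain
\[
Y_i(in)Y_j(jn')=\Phi_u\big((X(\tau_\rho))_\rho\big).
\]
Here $\Phi_u$ is a trigonometric polynomial in at most $2\ell$ variables which
does not depend on $(n,n')$. It is bounded by $4K^2$, its degree is at most
$2Hq^m\leq q^{2m}$, and its integral is $\tilde a_{ij}(u)$. The sum of the moduli
of its coefficients is bounded by a fixed power of $N$.

Order the variables by $\rho$ and decompose $\Phi_u-\tilde a_{ij}(u)$ as in
(\ref{2.5}). Take the component whose last variable is $X(\tau_\rho)$, index its
values along $J(u)$ by $t=\tau_\rho$, and put zero for all other $t$. By the
separation of the times, this is a $2m$-array with $K_0$ and $B$ independent of
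$N,u$ and $b$. So by (\ref{4.2}) it is likely that the inner sum in (\ref{4.8})
equals $|J(u)|\tilde a_{ij}(u)+O(mN^{\frac 12+2\ve})$. Summing over $u$ and using
(\ref{4.5}), we see that on the intersection of these events (\ref{4.8}) equals
\begin{equation}\label{4.9}
\sum_u|J(u)|a_{ij}(u)+O(N^{\frac 9{10}+2\ve}).
\end{equation}

Finally, as $(n,n')$ runs over the solutions of $in-jn'=\up u$, the number $in$
runs over one residue class modulo $ij/\up$. Therefore
\[
|J(u)|=b\Big(\frac{\up m}{ij}+O(1+|u|)\Big)\quad\mbox{for all}\quad u\in\bbZ.
\]
By (\ref{2.7}) and (\ref{2.8}), the sum in (\ref{4.9}) is $bmD_{ij}+O(N/m)$.
Together with (\ref{4.7}) this proves (\ref{4.4}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2.2}]
By (\ref{4.4}) with $T=2N$, the matrix $D$ is a limit of nonnegative definite
matrices. Join the martingale differences of Proposition \ref{prop4.3} for
$N=2^k$, $k\geq k_0$, and set $M(t)=0$ for $t\leq 2^{k_0}$. By the Borel--Cantelli
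lemma, almost surely
\[
\Psi(T)-\sum_{t\leq T}M(t)\ll T^{1/100},\qquad
\sum_{t\leq T}E(M(t)M(t)^*|\cG_{t-1})-TD\ll T^{19/20}.
\]
Since $|M(t)|\leq Ct^{1/100}$, the series in Theorem \ref{thm4.1} with $\be=1/20$
has only finitely many nonzero terms. Hence
$\Psi(T)-G(T)\ll T^{\frac 12-\gam}$ a.s. for some $\gam>0$, and (\ref{2.9})
follows from (\ref{2.6}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2.3}]
By (\ref{2.9}), $\sup_{0\leq t\leq 1}|Q_n(t)-n^{-1/2}Q(nt)|\to 0$ a.s. The process
$n^{-1/2}Q(n\,\cdot)$ has the law $\eta_Q$, which gives (i). It is the image of
$n^{-1/2}G(n\,\cdot)$, considered on $[0,\ell]$, under the continuous linear map
$f\mapsto\sum_jf_j(j\,\cdot)$. This map sends the unit ball of the reproducing
kernel space of $G$ onto that of $Q$. So (ii) follows from Strassen's theorem
\cite{Str}. Assertion (iii) for $n^{-1/2}Q(n\,\cdot)$ is Proposition 4.1 of
\cite{Ki}, and it passes to $Q_n$ since the uniform distance between the two
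tends to zero.
\end{proof}

\section{Law of iterated logarithm for the discrepancy}\label{sec5}

We prove Theorem \ref{thm2.4} by dyadic chaining, as in \cite{Ph} and \cite{Fk}.
Set $S_I(T)=\sum_{1\leq n\leq T}(\bbI_I(X(n))-|I|)$. The set
$\{y:\,q^uy\in I\}$ is periodic with period $q^{-u}$, so its intersection with
$I$ has Lebesgue measure within $2q^{-u}|I|$ of $|I|^2$. Hence
\begin{equation}\label{5.1}
\sig^2(I)\leq 5|I|.
\end{equation}
The square root of the asymptotic variance is a seminorm, so (\ref{5.1}) shows
that $\sig(I)$ depends continuously on the endpoints of $I$. By Corollary
\ref{cor2.3}, almost surely
\begin{equation}\label{5.2}
\limsup_{T\to\infty}\frac{|S_I(T)|}{\sqrt{2T\ln\ln T}}=\sig(I)
\end{equation}
for all intervals with dyadic rational endpoints. This gives the lower bound.

For the upper bound we use Freedman's inequality \cite{Fr}. It says that if a
martingale starts at 0 and has increments bounded by $b$, then the probability
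that its modulus reaches $y$ while the sum of the conditional variances is at
most $v$ does not exceed $2\exp(-y^2/(2v+2by))$.

Let $N=2^k$, and let $I$ be a dyadic interval of length $2^{-r}$, $1\leq r\leq k$.
Proposition \ref{prop4.3} applies to $F=\bbI_I$ with constants independent of
$I$. Put
\[
v_r=5\cdot 2^{-r}N+CN^{19/20},\qquad y_r=\big(8v_r(r+\ln\ln N)\big)^{1/2}.
\]
For large $N$ we have $CN^{1/100}y_r\leq v_r$, and therefore
\[
P\Big\{\max_{N<T\leq 2N}|S_I(T)-S_I(N)|>y_r+CN^{1/100}\Big\}\leq
2e^{-2r}(\ln N)^{-2}+CN^{-2}.
\]
The sum of these bounds over all such $I$ and all $k$ is finite. Thus almost
surely none of these events occurs once $k$ is large.

Fix $r_0$. For $a\in[0,1]$ let $a_0$ be the largest multiple of $2^{-r_0}$ not
exceeding $a$. The interval $[a_0,a)$ is a disjoint union of dyadic intervals,
at most one of each length $2^{-r}$ with $r_0<r\leq k$, and of a remainder
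contained in a dyadic interval $I'$ of length $2^{-k}$. The remainder
contributes at most $|S_{I'}(T)-S_{I'}(N)|+1$ to the increment over $(N,T]$.
Summing the bounds $y_r+CN^{1/100}$, we obtain almost surely for large $k$,
\[
\sup_a\max_{N<T\leq 2N}|S_{[a_0,a)}(T)-S_{[a_0,a)}(N)|\leq
C2^{-r_0/3}\sqrt{N\ln\ln N}+CN^{0.49},
\]
where $C$ does not depend on $r_0$. Now sum over $k$, and apply (\ref{5.2}) to
the finitely many intervals with endpoints in $2^{-r_0}\bbZ$. It follows that
the upper limit in Theorem \ref{thm2.4} is at most $\Sigma_q+C2^{-r_0/3}$. Letting
$r_0\to\infty$ completes the proof.\qed

\section{Shrinking targets}\label{sec6}

Here we prove Theorem \ref{thm2.5}. Fix a smooth function $\varphi$ with
$0\leq\varphi\leq 1$ which equals 1 on $[-\frac 14,\frac 14]$ and vanishes outside
$(-\frac 12,\frac 12)$. For small $r$ regard $\varphi_r(y)=\varphi(y/r)$ as a
function on $\bbT$, and put $\bar r=\int\varphi_r\in[r/2,r]$. If $r\geq N^{-2}$,
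then $\varphi_r$ is uniformly within $O(N^{-10})$ of its Fej\'er mean of order
$N^{30}$.

Put $\Del_0=(\ln N)^2$ and define exceptional times with $A=80$. Suppose that
$\Phi$ is uniformly within $O(N^{-10})$ of a trigonometric polynomial of degree
at most $q^\Del$, the moduli of whose coefficients add up to at most $N^{61}$.
If $n$ is not $(L,\Del)$-exceptional, then by the definition
\begin{equation}\label{6.1}
E\big(\Phi(X(n))|\cG_{n-L}\big)=\int\Phi(y)\,dy+O(N^{-10}).
\end{equation}

Suppose first that $\sum\psi(n)<\infty$. By monotonicity, $n\psi(n)\to 0$. Let
$N=2^k$ and $r=4\max(\psi(N),N^{-2})$. If $n\in(N,2N]$ is not
$(N,\Del_0)$-exceptional, then by (\ref{6.1}),
\[
P\{\|X(n)-z_n\|<\psi(n)\}\leq E\varphi_r(X(n)-z_n)\leq r+O(N^{-10}).
\]
By Corollary \ref{cor3.4} there are $O(N^{\al/2})$ exceptional times in $(N,2N]$,
and by Lemma \ref{lem3.5} each of them has probability $O(N^{-\al})$. Thus the
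probabilities for $n\in(N,2N]$ add up to $O(N\psi(N)+N^{-1}+N^{-\al/2})$. This is
summable in $k$, and the Borel--Cantelli lemma applies.

Now suppose that $\sum\psi(n)=\infty$. Let $N=4^k$ and $r=\min(\psi(3N),1/N)$. By
monotonicity, $\sum_kNr=\infty$. The series still diverges after we discard all
$k$ with $r<N^{-2}$, and we consider only large $k$ among those remaining.

Put $L=[\sqrt N]$. Let $J$ be the set of integers in $(2N,3N]$ which are neither
$(L,\Del_0)$-exceptional nor $(N,3L)$-exceptional. By Corollary \ref{cor3.4} we
have excluded $O(N^{\frac 12+\ve})$ integers, and so $|J|\geq N/2$. Set
\[
\chi_n=\varphi_r(X(n)-z_n)\quad\mbox{and}\quad W=\sum_{n\in J}\chi_n.
\]
By (\ref{6.1}), $E(\chi_n|\cG_{n-L})=\bar r+O(N^{-10})$ for $n\in J$. Hence
$E(W|\cG_N)\geq Nr/5$.

Next, let $n'\leq n$ belong to $J$ and put $u=n-n'$. If $u\geq 2L$, then
$\chi_{n'}$ varies by $O(N^2q^{-L})$ on the atoms of $\cG_{n-L}$, and so
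\[
E(\chi_{n'}\chi_n|\cG_N)=\bar r^2+O(N^{-10}).
\]
If $u<2L$, then $\chi_{n'}\chi_n=\Phi(X(n'))$, where
$\Phi(y)=\varphi_r(y-z_{n'})\varphi_r(q^uy-z_n)$. The product of the two Fej\'er
approximations has degree at most $q^{3L}$. The time $n'$ is not
$(N,3L)$-exceptional and $\cG_N\subset\cG_{n'-N}$, so (\ref{6.1}) gives
\[
E(\chi_{n'}\chi_n|\cG_N)=\int\Phi(y)\,dy+O(N^{-10})\leq
\bar r^2+Cq^{-u}r+O(N^{-10}).
\]
In the last step we used that the first factor of $\Phi$ has bounded variation,
uniformly in $r$, while the second has period $q^{-u}$ and integral $\bar r$.
Since $N^{-1}\leq Nr\leq 1$, summation yields $E(W^2|\cG_N)\leq CNr$. By the
Cauchy--Schwarz inequality,
\[
P\{W>0\,|\,\cG_N\}\geq cNr\quad\mbox{a.s.}
\]

Let $A_k$ be the union of the atoms of $\cG_{4N}$ which meet $\{W>0\}$. On $A_k$
there is $n\in(2N,3N]$ such that
\[
\|X(n)-z_n\|\leq r/2+pq^{-N}<r\leq\psi(n).
\]
We have $A_k\in\cG_{4^{k+1}}$ and $\sum_kP(A_k|\cG_{4^k})=\infty$ a.s. By L\'evy's
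conditional Borel--Cantelli lemma, infinitely many of the events $A_k$ occur
almost surely. This completes the proof of Theorem \ref{thm2.5}.\qed

\end{document}
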